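\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\topic}[1]{\medskip\noindent\refstepcounter{subsection}{\bf\thesubsection\ #1.}\ }
\newcommand{\statement}[1]{\medskip\noindent{\bf #1:}\ }
\newcommand{\Proof}{\medskip\noindent\underline{Proof:}\ }
\newcommand{\QED}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\LARGE Minimal surfaces in the three-sphere\\[2mm] bounded by a round circle}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that every round circle in $S^3$ other than a great circle bounds
embedded orientable minimal surfaces of every sufficiently large genus.
In particular it bounds infinitely many minimal surfaces, which answers a
question of Bernstein and Ketover. The main step is a spectral gap for the
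Lawson surfaces that is uniform in the genus.
\end{abstract}

\textbf{Introduction.}
A round circle in $\R^3$ bounds only one compact minimal surface, the flat
disc. The convex hull argument behind this fact applies in $S^3$ only to
surfaces that stay in a hemisphere. A circle of spherical radius $r<\pi/2$
lies on a unique great sphere and cuts it into two minimal discs, and one
would like to know what else it bounds.

For a great circle, Hardt and Simon \cite{HarS} proved that the only
embedded orientable minimal surfaces with this boundary are the hemispheres.
Non-orientable ones do exist. Lawson \cite{Law} found a M\"obius band, and
Bernstein and Ketover \cite{BerK} recently gave examples of arbitrarily
large genus. In Question 7.10 of \cite{BerK} they ask how many minimal
surfaces are bounded by a round circle in $S^3$. We treat all the remaining
circles, and find that orientability is then no obstruction.

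\statement{Theorem}
{\it Let $\Gamma\subset S^3$ be a round circle of radius $r\in(0,\pi/2)$.
There is a number $g_0=g_0(r)$ such that for every $g\ge g_0$ there exists a
compact, connected, orientable minimal surface $M_g\subset S^3$ of genus $g$,
smoothly embedded up to its boundary, with $\partial M_g=\Gamma$. The area of
$M_g$ tends to $6\pi+2\pi\cos r$ as $g\to\infty$.}

\medskip
Thus the uniqueness theorem of Hardt and Simon is unstable: arbitrarily small
perturbations of a great circle bound infinitely many embedded orientable
minimal surfaces. We do not determine the least possible $g_0$, and we do
not classify the minimal surfaces bounded by $\Gamma$.

The surfaces $M_g$ come from the Lawson surfaces $\xi_{g,1}$. For large $g$
these resemble two orthogonal great spheres, joined by a row of small handles
along their common circle, see Kapouleas \cite{Kap2} and Heller, Heller and
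Traizet \cite{HelHT}. We place $\Gamma$ on one of the two spheres. Near
$\Gamma$ the Lawson surface approaches that sphere faster than any power of
$1/g$, so after removing a disc we have a very accurate approximate solution.
To correct it we need a bound for the inverse of the Jacobi operator.
Kapouleas and Wiygul \cite{KapW} computed the index and nullity of each
$\xi_{g,1}$, but we need an estimate that is uniform in $g$ and survives the
removal of a disc of fixed size. We prove that on the variations which
respect certain half-turns preserving $\Gamma$,

(i) the first Jacobi eigenvalue of $\xi_{g,1}$ equals $-2$, with a component
of the unit normal as eigenfunction, and

(ii) the second eigenvalue is at least $2$ when $g$ is large.

\noindent
Removing the disc can only raise the second eigenvalue, and it hardly changes
the first.

Symmetric desingularizations of surfaces meeting along a circle go back to
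Kapouleas \cite{Kap1}. Among those with boundary, the construction of
Kapouleas and Li \cite{KapL} in the unit ball is close in spirit to ours.
Since we start from an exact solution, we need no unbalancing parameters.

The paper is arranged as follows. Section 1 fixes notation, recalls Lawson's
construction and exhibits the first eigenfunction. In Section 2 we derive the
estimates for large genus that we need. Section 3 proves the spectral gap, and
in Section 4 we prescribe the boundary and prove the Theorem.

\section{Notation and preliminary results}

We write points of $S^3\subset\C\times\R\times\R$ as $p=(z,x,y)$ and put
\[
  \rho=\sqrt{x^2+y^2},\qquad S=\{y=0\},\qquad x_0=\cos r\in(0,1).
\]
After an isometry, $\Gamma=S\cap\{x=x_0\}$. Throughout, $m=g+1$ is a large
integer. The letters $c,C$ denote positive constants that are independent of
$m$ and may change from line to line. Balls in a surface are intrinsic balls.

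\topic{Minimal surfaces}\label{basic}
Let $\nu$ be the unit normal and $A$ the second fundamental form of a minimal
surface in $S^3$. As $\R^4$-valued functions, $p$ and $\nu$ satisfy
\begin{equation}\label{eq:lap}
  \Delta p=-2p,\qquad \Delta\nu=-|A|^2\nu .
\end{equation}
We denote the last two components of $\nu$ by $\nu_x,\nu_y$. Then
\begin{equation}\label{eq:grad}
  |\nabla x|^2=1-x^2-\nu_x^2,\qquad |\nabla y|^2=1-y^2-\nu_y^2 .
\end{equation}
The Jacobi operator is $J=\Delta+|A|^2+2$.

The Sobolev inequality of Michael and Simon \cite{MicS}, applied in $\R^4$,
gives $(\int v^2)^{1/2}\le C\int(|\nabla v|+|v|)$ for compactly supported
Lipschitz functions $v$. If the area $a$ of $\{v\ne0\}$ is below an absolute
constant, the Cauchy--Schwarz inequality turns this into
\begin{equation}\label{eq:FK}
  \int v^2\le Ca\int|\nabla v|^2 .
\end{equation}

Consider a sequence of closed oriented minimal surfaces in $S^3$ with base
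points $p_m$, and numbers $\lambda_m\to\infty$. Suppose that for each $K$ we
eventually have $|A|\le C\lambda_m$ on the ball of radius $K/\lambda_m$ about
$p_m$. After dilation by $\lambda_m$, a subsequence converges smoothly, as
pointed immersions, to a complete connected oriented minimal surface immersed
in $\R^3$. We call it a \emph{blow-up}. We use two classical facts about
such a surface $M$.

(a) If $M$ is stable, or equivalently if $\Delta u+|A|^2u=0$ has a positive
solution on $M$, then $M$ is a plane \cite{FisS}.

(b) If $0<\int_M|A|^2\le8\pi$, then $M$ is a catenoid or Enneper's surface
\cite[\S9]{Oss}.

\topic{Lawson surfaces}\label{lawson}
Let $P_j=(e^{i\pi j/m},0,0)$ for $j\in\Z$, and let $Q=(0,1,0)$ and
$Q'=(0,0,1)$. Denote by $\alpha_j$ the great circle through $P_j$ and $Q$,
and by $\beta_j$ the one through $P_j$ and $Q'$. We call these circles
\emph{axes}. The half-turns about them are
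\[
  R_j(z,x,y)=(e^{2\pi ij/m}\bar z,\,x,\,-y),\qquad
  R_j'(z,x,y)=(e^{2\pi ij/m}\bar z,\,-x,\,y).
\]
The geodesic quadrilateral $P_0QP_1Q'$ consists of four edges of the
tetrahedron $T=\{0\le\arg z\le\pi/m,\ x\ge0,\ y\ge0\}$.

\statement{Theorem \cite{Law}}
{\it The quadrilateral $P_0QP_1Q'$ bounds an embedded least area disc $D$,
whose interior lies in the interior of $T$. The $4m$ images of $D$ under the
group generated by all $R_j$ and $R_j'$ form a closed embedded minimal
surface $\Sigma=\xi_{m-1,1}$ of genus $m-1$.}

\medskip
We call the images of $D$ \emph{tiles}. They are stable, and each of the $2m$
wedges $\pi j/m\le\arg z\le\pi(j+1)/m$ contains two of them. The set
$\Sigma\cap S$ is the union of the $\alpha_j$, the set $\Sigma\cap\{x=0\}$ is
the union of the $\beta_j$, and $\Sigma\cap\{z=0\}=\{\pm Q,\pm Q'\}$.

Comparison with the two faces of $T$ that contain the edge $P_0P_1$ bounds
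the area of $D$. The angles of $D$ are $\pi/2,\pi/2,\pi/m,\pi/m$, and its
Gauss curvature is $1-|A|^2/2$. With the Gauss--Bonnet formula we obtain
\begin{equation}\label{eq:tile}
  |D|\le\frac{2\pi}{m},\qquad
  \int_D|A|^2=2\Bigl(|D|+\pi-\frac{2\pi}{m}\Bigr)\le2\pi,\qquad
  |\Sigma|\le8\pi .
\end{equation}
Each of the half-turns $R$ satisfies $\nu\circ R=-R\nu$, as one sees on its
axis. Hence
\begin{equation}\label{eq:parity}
  \nu_x\circ R_j=-\nu_x,\qquad \nu_x\circ R_j'=\nu_x .
\end{equation}
The rotation $R_1R_0=R_1'R_0'$ multiplies $z$ by $e^{2\pi i/m}$. A function
preserved by this rotation will be called \emph{periodic}.

\topic{A positive solution}\label{positive}
We put
\[
  \Omega=\Sigma\cap\{y>0\},\qquad \phi=\nu_x .
\]
By \eqref{eq:lap} and \eqref{eq:parity}, $\phi$ is periodic, vanishes on every
$\alpha_j$ and solves $\Delta\phi+|A|^2\phi=0$.

\statement{Lemma}
{\it For a suitable choice of $\nu$ we have $\phi>0$ on $\Omega$. Likewise
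$\nu_y\neq0$ wherever $x\ne0$.}

\Proof
The function $\operatorname{Im}z$ is positive and superharmonic in the
interior of $D$, and vanishes on the edge $P_0Q'$. By Hopf's lemma, the inward
conormal along the open edge has a non-zero component in the direction
$(i,0,0)$. This conormal and $\nu$ form an orthonormal basis of the plane
spanned by $(i,0,0)$ and $(0,1,0)$, so $\phi\ne0$ on the open edge. The same
argument applies to $P_1Q'$, and at $Q'$ we have $\phi=\pm1$. We choose $\nu$
such that $\phi(Q')=1$. Then $\phi\ge0$ on $\partial D$.

Consequently $v=\min(\phi,0)$ lies in $H^1_0(D)$ and satisfies
$\int_D|\nabla v|^2-|A|^2v^2=0$. By stability the left side is at least
$2\int_Dv^2$. Hence $\phi\ge0$ on $D$, and $\phi>0$ in the interior by the
strong maximum principle. The first claim follows from \eqref{eq:parity}. For
the second, exchange the roles of $x$ and $y$.
\QED

\section{Lawson surfaces of large genus}

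The picture in this section is well known, see \cite{HelHT,Kap2}. We derive
the precise statements that we use from Section 1.

\topic{Area and curvature}\label{curv}

\statement{Lemma}
{\it For all $s>0$,
\begin{equation}\label{eq:area}
  |\Sigma\cap\{\rho\le s\}|\le Cs,\qquad |D\cap\{\rho\le s\}|\le Cs/m .
\end{equation}
Moreover, everywhere on $\Sigma$,
\begin{equation}\label{eq:curv}
  |A|\le C\,(\rho+1/m)^{-1}.
\end{equation}}

\Proof
Multiply $\Delta x=-2x$ by the truncation of $x$ at the levels $\pm s$ and
integrate over $\Sigma$. This gives $\int_{\{|x|\le s\}}|\nabla x|^2\le16\pi s$,
and the same holds for $y$. By \eqref{eq:grad} we have
$|\nabla x|^2+|\nabla y|^2\ge1-\rho^2$. This proves the first inequality of
\eqref{eq:area} for $s\le1/2$, and for larger $s$ it follows from
\eqref{eq:tile}. The second follows by symmetry.

Suppose that the maximum of $(\rho+1/m)|A|$, attained at $p_m$, tends to
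infinity along a sequence of values of $m$. Let $\lambda_m=|A(p_m)|$. Since
$\rho$ is $1$-Lipschitz, a blow-up $M$ exists, and it is not flat.

If $\lambda_m\rho(p_m)\to\infty$, then the balls of radius $K/\lambda_m$
about $p_m$ eventually miss $\{y=0\}$ or $\{x=0\}$. By Lemma \ref{positive},
one of $\nu_x,\nu_y$ has no zero there. Normalizing it at $p_m$ and using
Harnack's inequality, we get a positive solution of $\Delta u+|A|^2u=0$ on
$M$, contrary to \ref{basic}(a). So we may assume that $\lambda_m\rho(p_m)$ is
bounded, and therefore $\lambda_m/m\to\infty$.

Each of the balls then eventually meets at most two wedges, hence at most
four tiles. By \eqref{eq:tile} we have $\int_M|A|^2\le8\pi$. A limit of
embedded surfaces has no transverse self-intersections, so $M$ is a catenoid
by \ref{basic}(b). It contains no straight line. Thus the balls eventually
meet no axis and lie in a single tile. It follows that $M$ is stable, a
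contradiction.
\QED

By elliptic regularity we also have $|\nabla^kA|\le C_k(\rho+1/m)^{-k-1}$. In
particular the dilated surfaces $m\Sigma$ have uniformly bounded geometry.

\topic{The four wings}\label{wings}

\statement{Lemma}
{\it For every $\varepsilon>0$ there is $L(\varepsilon)$ such that at each
point of $\Sigma$ with $\rho\ge L(\varepsilon)/m$, either
\[
  |x|\le\varepsilon\rho\ \text{ and }\ |\nu_x|\ge1-\varepsilon,
  \qquad\text{or}\qquad
  |y|\le\varepsilon\rho\ \text{ and }\ |\nu_y|\ge1-\varepsilon .
\]}

\Proof
Let $p_m\in\Sigma$ and $s=\rho(p_m)$, where $ms\to\infty$. By \eqref{eq:curv},
for a small $c$ the balls of radius $cs$ about $p_m$ subconverge, after a
translation in $z$ and dilation by $1/s$, to a real analytic disc in $\R^4$.
A sub-ball of radius $\eta s$ has area at least $c\eta^2s^2$. For fixed $\eta$
this eventually exceeds the bound $Cs/m$ in \eqref{eq:area}. So the sub-ball
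is not contained in one tile, and it meets an axis, where $xy=0$. Hence the
product of the last two coordinates vanishes on the limit disc. By
analyticity one of them vanishes identically. If it is the limit of $x/s$,
then $x/s\to0$ and $\nabla x\to0$ at $p_m$, and \eqref{eq:grad} gives
$|\nu_x|\to1$. The other case is symmetric.
\QED

We fix $L\ge\max\{1,L(1/10)\}$, subject to one further lower bound in
\ref{flat}. The set $\Omega\cap\{\rho\ge L/m\}$ is the disjoint union of two
relatively closed sets
\[
  W=\Omega\cap\{\rho\ge L/m,\ |x|\le\rho/10\},\qquad
  V=\Omega\cap\{\rho\ge L/m,\ y\le\rho/10\}.
\]
The set $W$ is compact, and $\phi\ge9/10$ on $W$. Define
\[
  \Pi(z,x,y)=\frac{(z,y)}{\sqrt{1-x^2}}\in S^2,\qquad t=\frac{y}{\sqrt{1-x^2}},
\]
and write $t$ also for the height function on $S^2$. On $W$ we have
$0.99\le t/\rho\le1.01$. The singular values of $d\Pi$ on $TW$ are
$\phi/(1-x^2)$ and $1/\sqrt{1-x^2}$, and so they lie in $[0.9,1.01]$.

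For $2L/m\le s\le1/2$ let $W_s=W\cap\{t\ge s\}$. This compact set lies in the
interior of $W$. Hence $\Pi$ is a covering map from $W_s$ onto the cap
$\{t\ge s\}\subset S^2$. The only preimage of the pole is $Q'$, so
\begin{equation}\label{eq:graph}
  \Pi:W_s\to\{t\ge s\}\ \text{ is a diffeomorphism.}
\end{equation}
For fixed $s$ the Lemma shows that $x\to0$ and $\phi\to1$ uniformly on $W_s$
as $m\to\infty$. In particular both singular values tend to $1$.

\topic{Decay near the circle}\label{decay}
From now on $\epsilon_m$ stands for any quantity of the form $Ce^{-c\sqrt m}$,
with constants that may depend on $r$.

\statement{Lemma}
{\it For large $m$ there is a function $h$ on the cap
$S\cap\{x\ge x_0/2\}$ whose normal graph
\[
  G=\{\,q\cos h(q)+Q'\sin h(q)\,\}
\]
satisfies $\Sigma\cap\{x\ge x_0/2\}\subset G\subset\Sigma$. We have
$h\circ R_j=-h$ and $\|h\|_{C^5}\le\epsilon_m$.}

\Proof
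Apply Lemma \ref{wings} with $\varepsilon<x_0/8$. On $\Sigma\cap\{x\ge x_0/8\}$
the first alternative is impossible, so there
\begin{equation}\label{eq:small}
  y\to0,\qquad|\nu_y|\to1,\qquad\phi\to0\qquad\text{uniformly as }m\to\infty.
\end{equation}
Let $G=\Sigma\cap\{x\ge x_0/4,\ x/\sqrt{1-y^2}\ge x_0/2\}$. For large $m$ this
set lies in $\{x\ge x_0/3\}$. The argument for \eqref{eq:graph}, with $x$ and
$y$ exchanged, shows that $G$ is a graph as stated, and $G$ is invariant under
$R_j$.

To estimate $y=\sin h$ we use an exponential weight in the manner of Agmon
\cite{Agm}. Let $w=\chi(x)e^{\gamma x}$, where $\chi$ is a fixed cut-off
function that vanishes for $x\le x_0/8$ and equals $1$ for $x\ge x_0/4$. Then
$wy=0$ on $\partial D$. From \eqref{eq:FK}, \eqref{eq:tile} and
$\Delta y=-2y$ we get
\[
  c_1m\int_Dw^2y^2\le\int_D|\nabla(wy)|^2=\int_D(|\nabla w|^2+2w^2)y^2
  \le(2\gamma^2+2)\int_Dw^2y^2+Ce^{\gamma x_0/2}
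\]
with an absolute constant $c_1>0$. With $\gamma^2=c_1m/8$ this yields
\[
  \int_{D\cap\{x\ge3x_0/10\}}y^2\le Ce^{-\gamma x_0/10}.
\]
We sum over the $2m$ tiles in $\{x\ge0\}$. By Lemma \ref{curv} the geometry of
$\Sigma$ is uniformly bounded on $\{x\ge x_0/8\}$. Interior estimates for
$\Delta y=-2y$ now give the bound for $h$.
\QED

\topic{A tubular neighbourhood}\label{tube}
The following standard fact, compare \cite{How}, will give embeddedness.

\statement{Lemma}
{\it The normal exponential map of $\Sigma$ is an embedding of
$\Sigma\times(-c/m,c/m)$.}

\Proof
By \eqref{eq:curv} the focal distance is at least $c/m$. Write the principal
curvatures at a point as $\pm\tan a$. Below the focal distance, a parallel
surface at distance $d>0$ has mean curvature $\tan(d+a)+\tan(d-a)>0$ with
respect to the normal pointing away from $\Sigma$. Suppose injectivity first
fails at such a distance $d$. Then two sheets of the boundary of the tube
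touch with opposite outward normals. In normal coordinates at the point of
contact they are graphs $f_1\le f_2$, and at that point
$\Delta f_1>0>\Delta f_2$. This is impossible at a minimum of $f_2-f_1$.
\QED

\section{The spectral gap}

\topic{The quadratic form}\label{form}
For $u\in H^1_0(\Omega)$ put
\[
  \E(u)=\int_\Omega|\nabla u|^2-|A|^2u^2 .
\]
If $u$ is Lipschitz with compact support in $\Omega$, then integration by
parts, as in \cite{FisS}, gives
\begin{equation}\label{eq:ground}
  \E(u)=\int_\Omega\phi^2\,|\nabla(u/\phi)|^2 .
\end{equation}
Hence for any Lipschitz function $\chi$ with values in $[0,1]$,
\begin{equation}\label{eq:cut}
  \E(\chi u)\le2\,\E(u)+2\int_\Omega|\nabla\chi|^2u^2 .
\end{equation}
We will show that if $\E(u)$ and $\int u^2$ are bounded, then almost all of
$\int u^2$ comes from $W$. There $\E$ is close to the Dirichlet integral of a
hemisphere.

\topic{The wings along $S$}\label{flat}

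\statement{Lemma}
{\it If $L$ is a large enough absolute constant, then for large $m$, all
$u\in C_c^\infty(\Omega)$ and all $s\ge L/m$,
\begin{equation}\label{eq:hardy}
  \int_{V\cap\{\rho\ge2s\}}\frac m\rho\,u^2
  \le C\,\E(u)+\frac C{s^2}\int_{V\cap\{\rho\le2s\}}u^2 .
\end{equation}}

\Proof
Let $v$ be a Lipschitz function on a tile that vanishes on its boundary and
where $\rho\le L/m$. Choose functions $\chi_i(\rho)$ supported in
$\{2^{-i}\le\rho\le2^{2-i}\}$ with $\sum\chi_i^2=1$ and
$\sum|\nabla\chi_i|^2\le C/\rho^2$. Applying \eqref{eq:FK} and \eqref{eq:area}
to each $\chi_iv$, we get
\[
  \int|\nabla v|^2+C\int\frac{v^2}{\rho^2}
  \ge\sum_i\int|\nabla(\chi_iv)|^2\ge c\int\frac m\rho\,v^2 .
\]
These constants do not depend on $L$. We have $|A|^2\le C/\rho^2$, and
$\rho^{-2}\le L^{-1}m/\rho$ on the support of $v$. So for large $L$,
\[
  \int|\nabla v|^2-|A|^2v^2\ge\frac c2\int\frac m\rho\,v^2 .
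\]
Now let $\chi$ vanish outside $V\cap\{\rho\ge s\}$ and equal $1$ on
$V\cap\{\rho\ge2s\}$, with $|\nabla\chi|\le C/s$. The set $V$ meets no
$\beta_j$, and $u$ vanishes near the $\alpha_j$. So the last inequality
applies to $v=\chi u$ on every tile. Sum over the tiles and use \eqref{eq:cut}.
\QED

\topic{The handles}\label{handles}
With $L$ now fixed, we put
\[
  Z=\Omega\setminus W_{2L/m},\qquad B=W_{2L/m}\cap\{t\le4L/m\},\qquad
  \omega=\frac m{\rho+1/m}.
\]
Then $V\subset Z\subset V\cup\{\rho\le3L/m\}$. We have $\omega\le m^2$, and
$|A|^2\le C\omega$ by \eqref{eq:curv}.

\statement{Lemma}
{\it For large $m$ and all periodic $u\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:core}
  \int_Z\omega u^2\le C\,\E(u)+Cm^2\int_Bu^2 .
\end{equation}}

\Proof
Otherwise there are $m\to\infty$ and periodic functions $u=u_m$ with
\[
  \int_Z\omega u^2=m,\qquad \E(u)+m^2\int_Bu^2=o(m).
\]
Let $\chi$ equal $1$ on $Z$, vanish on $W_{4L/m}$, and be affine in $t$ on
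$B$. Put $v=\chi u$, extended by zero to $\Sigma$. By \eqref{eq:cut} we have
$\E(v)=o(m)$. Also $\int\omega v^2\le Cm$, and therefore
$\int|\nabla v|^2=\E(v)+\int|A|^2v^2\le Cm$. Since $v$ is periodic, on each
tile in $\overline\Omega$ we have
\begin{equation}\label{eq:pertile}
  \int|\nabla v|^2+\omega v^2\le C,\qquad
  \int\phi^2|\nabla(v/\phi)|^2\to0 .
\end{equation}

Inequality \eqref{eq:hardy} with $s=L/m$ shows that
$m^2\int_{\{\rho\le3L/m\}}v^2\ge cm$. By Lemma \ref{curv}, the set
$\Sigma\cap\{\rho\le3L/m\}$ is covered by at most $Cm$ balls of radius $1/m$
centred in it. So one of these balls, with centre $p_m$, satisfies
$m^2\int v^2\ge c$.

Let $M$ be a blow-up at the points $p_m$ with $\lambda_m=m$. A ball of radius
$K/m$ about $p_m$ meets a bounded number of tiles. By \eqref{eq:pertile} and
Rellich's theorem we may assume that $v$ converges, weakly in $H^1_{\rm loc}$
and strongly in $L^2_{\rm loc}$, to a function $v_\infty\ne0$ on $M$. We may
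also assume that $my$ converges smoothly to a harmonic function $Y$, and
$\phi$ to a solution $\phi_\infty$ of
$\Delta\phi_\infty+|A|^2\phi_\infty=0$. The axes that stay at bounded rescaled
distance from $p_m$ converge to straight lines in $M$, which we call
$\alpha$-lines and $\beta$-lines. Each line of one kind is crossed
orthogonally, at a limit of vertices $P_j$, by a line of the other kind. Along
a $\beta$-line, $Y$ is an arclength parameter.

The surface $M$ contains such lines. Otherwise it would be a limit of balls
inside single tiles, hence stable, hence a plane. But by \eqref{eq:area} its
area growth would be at most linear. On a $\beta$-line we have
$\phi_\infty\ge9/10$ where $Y$ is large. So $Y$ takes both signs and
$\phi_\infty\not\equiv0$. The zero set of $Y$ has measure zero, and
$v_\infty=0$ on $\{Y<0\}$.

Let $O$ be a component of $\{Y>0\}$. By Lemma \ref{positive} we have
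$\phi_\infty\ge0$ on $O$, and then $\phi_\infty>0$ on $O$ by the maximum
principle and analyticity. By \eqref{eq:pertile} there is a constant $k$ with
$v_\infty=k\phi_\infty$ on $O$. We show that $k=0$.

A non-constant harmonic function changes sign near each of its zeros. So
every zero of $Y$ is a limit of points of $\Sigma\cap S$, and lies on an
$\alpha$-line. In particular $\partial O$ meets an $\alpha$-line $\ell$.
Distinct $\alpha$-lines are at distance at least $\pi$ in $\R^3$, and $M$ has
bounded curvature. Hence $\ell$ has a strip neighbourhood in $M$ in which $Y$
vanishes only on $\ell$. One side of this strip lies in $O$, and $Y<0$ on the
other. Therefore $O$ contains the half $\{Y>0\}$ of the $\beta$-line that
crosses $\ell$. A point of this half-line with $Y>5L$ has a neighbourhood that
is a limit of subsets of $W_{4L/m}$, where $v=0$. Thus $k=0$.

This holds for every $O$, so $v_\infty=0$, a contradiction.
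\QED

\statement{Corollary}
{\it For large $m$, all periodic $u\in H^1_0(\Omega)$ and $4L/m\le s\le1/2$,
\begin{equation}\label{eq:tight}
  \int_{\Omega\setminus W_s}u^2\le
  C\Bigl(s+\frac1{ms^2}\Bigr)\Bigl(\E(u)+\int_\Omega u^2\Bigr).
\end{equation}}

\Proof
By density we may take $u\in C^\infty_c(\Omega)$. Let $N=\E(u)+\int u^2$. By
\eqref{eq:graph} and \eqref{eq:ground}, the quotient $u/\phi$ defines a
function on the cap $\{t\ge2L/m\}$ whose squared $H^1$ norm is at most $CN$.
The trace inequality on the circles of constant height gives
\[
  \int_{W_{2L/m}\cap\{t\le s\}}u^2\le CsN .
\]
Taking $s=4L/m$ here and using \eqref{eq:core}, we find
$\int_Z\omega u^2\le CmN$. Therefore $\int_{Z\cap\{\rho\le2s\}}u^2\le CsN$. The
rest of $Z$ lies in $V\cap\{\rho\ge2s\}$, where \eqref{eq:hardy} bounds
$\int u^2$ by $CN/(ms^2)$.
\QED

\topic{Odd functions}\label{gap}
We call a function $u$ on $\Sigma$ \emph{odd} if $u\circ R_j=-u$ for all $j$.
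Since $\nu\circ R_j=-R_j\nu$, the normal graph of an odd function is invariant
under all $R_j$. Odd functions are periodic and vanish on the $\alpha_j$.
Restriction to $\Omega$ identifies the odd functions in $H^1(\Sigma)$ with the
periodic functions in $H^1_0(\Omega)$.

\statement{Proposition}
{\it Let $\mu_1\le\mu_2\le\dots$ be the eigenvalues of $-J$ on the odd
functions on $\Sigma$. Then $\mu_1=-2$, and $\mu_2\ge2$ for large $m$.}

\Proof
On $\Omega$ the quadratic form of $-J$ is $\E(u)-2\int u^2$. We have $\E\ge0$,
and $\phi$ is odd with $-J\phi=-2\phi$. So $\mu_1=-2$.

If the second claim fails, there are $m\to\infty$ and periodic functions
$u\in H^1_0(\Omega)$ with
\[
  \int_\Omega u^2=1,\qquad\int_\Omega u\phi=0,\qquad\E(u)\le4 .
\]
By \eqref{eq:ground} and density,
$\int_{W_s}\phi^2|\nabla(u/\phi)|^2\le4$. We transplant $u/\phi$ to $S^2$ by
\eqref{eq:graph}. A subsequence converges, weakly in $H^1$ and strongly in
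$L^2$ on each cap $\{t\ge s\}$ with $s>0$, to a function $f$ on the open
hemisphere with $\int|\nabla f|^2\le4$.

By \eqref{eq:tight} we have
$\limsup_m\int_{\Omega\setminus W_s}u^2\le Cs$. Since $|\phi|\le1$ and
$|\Omega|\le4\pi$, letting $s\to0$ gives $\int f^2=1$ and $\int f=0$. As $u$
is periodic and $m\to\infty$, the function $f$ depends only on $t$.

The even reflection of $f$ belongs to $H^1(S^2)$. It is rotationally
invariant, even in $t$ and of mean zero. So it is orthogonal to all spherical
harmonics of degree at most one, and $\int|\nabla f|^2\ge6\int f^2=6$. This is
a contradiction.
\QED

\section{Prescribing the boundary}

\topic{The approximate solution}\label{approx}
Let $\chi(x)$ be a fixed smooth function that equals $1$ for $x\le0.6\,x_0$
and vanishes for $x\ge0.8\,x_0$. In $\Sigma$, replace the graph $G$ of $h$ from
Lemma \ref{decay} by the graph of $\chi h$. The new surface contains the cap
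$S\cap\{x\ge0.8\,x_0\}$. Remove the open cap $S\cap\{x>x_0\}$ from it, and call
the result $\widehat M$.

The surface $\widehat M$ is compact, connected and orientable. It has genus
$m-1$ and boundary $\Gamma$, and it is invariant under all $R_j$. Its mean
curvature $\widehat H$ is supported in the transition region and satisfies
$\|\widehat H\|_{C^3}\le\epsilon_m$.

We identify points of the two graphs that lie over the same point of $S$.
This parametrizes $\widehat M$, equivariantly under the $R_j$, by a domain
$\Sigma'\subset\Sigma$ that contains $\Sigma\cap\{x\le x_0/2\}$. The
parametrization differs from the inclusion by at most $\epsilon_m$ in $C^5$.
Let $\widehat J=\Delta+|A|^2+2$ be the Jacobi operator of $\widehat M$.

\statement{Lemma}
{\it For large $m$, the Dirichlet problem for $\widehat J$ on odd functions
has no eigenvalue in $(-1,1)$.}

\Proof
First consider the Dirichlet eigenvalues $\mu_1'\le\mu_2'\le\dots$ of $-J$ on
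the odd functions on $\Sigma'$. Domain monotonicity and Proposition \ref{gap}
give $\mu_2'\ge2$. Let $\zeta(x)$ be a fixed cut-off function that equals $1$
for $x\le x_0/4$ and vanishes for $x\ge x_0/2$. Then $\zeta\phi$ is an odd test
function on $\Sigma'$. Integration by parts and \eqref{eq:small} give
\[
  \E(\zeta\phi)=\int_\Omega\phi^2|\nabla\zeta|^2\to0,
  \qquad\text{while}\qquad
  \int_\Omega\zeta^2\phi^2\ge\int_{W_{1/2}}\phi^2\ge c .
\]
Hence $\mu_1'\le-2+o(1)$.

Let $I(u)=\int_{\Sigma'}|\nabla u|^2-(|A|^2+2)u^2$. The squared $L^2$ norms on
$\widehat M$ and on $\Sigma'$ agree up to a factor $1+O(\epsilon_m)$. By
\eqref{eq:curv}, the quadratic form of $-\widehat J$ differs from $I$ by at
most
\[
  \epsilon_m\int_{\Sigma'}\bigl(|\nabla u|^2+u^2\bigr)
  \le\epsilon_m\Bigl(I(u)+Cm^2\int_{\Sigma'}u^2\Bigr).
\]
Since $m^2\epsilon_m\to0$, the min-max principle shows that the first odd
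eigenvalue of $-\widehat J$ is at most $-2+o(1)$, and that the second is at
least $2-o(1)$.
\QED

\topic{Proof of the Theorem}
We measure H\"older norms on $\widehat M$ in the metric dilated by the factor
$m$. In this metric $\widehat M$ and its boundary have uniformly bounded
geometry. Let $\mathcal X$ be the space of odd $C^{2,1/2}$ functions that
vanish on $\Gamma$, and let $\mathcal Y$ be the space of odd $C^{0,1/2}$
functions.

By Lemma \ref{approx}, the operator $\widehat J:\mathcal X\to\mathcal Y$ is
invertible, and in the undilated metric
$\|u\|_{L^2}\le\|\widehat Ju\|_{L^2}\le C\|\widehat Ju\|_{\mathcal Y}$. The
interior and boundary Schauder estimates on balls of radius comparable to
$1/m$ then give
\begin{equation}\label{eq:inverse}
  \|u\|_{\mathcal X}\le
  C\bigl(m^{-2}\|\widehat Ju\|_{\mathcal Y}+m\|u\|_{L^2}\bigr)
  \le Cm\|\widehat Ju\|_{\mathcal Y}.
\end{equation}

For $\|u\|_{\mathcal X}\le c/m$ the normal graph of $u$ over $\widehat M$ is an
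immersed surface with boundary $\Gamma$, invariant under all $R_j$. Its mean
curvature is an odd function of the form
$\widehat H+\widehat Ju+\mathcal N(u)$ with $\mathcal N(0)=0$. Dilation by $m$
multiplies the height of the graph by $m$ and divides its mean curvature by
$m$. So the usual quadratic estimate in bounded geometry reads
\begin{equation}\label{eq:quad}
  \|\mathcal N(u)-\mathcal N(v)\|_{\mathcal Y}\le
  Cm^3\bigl(\|u\|_{\mathcal X}+\|v\|_{\mathcal X}\bigr)\|u-v\|_{\mathcal X}.
\end{equation}
We have $\|\widehat H\|_{\mathcal Y}\le\epsilon_m$. By \eqref{eq:inverse} and
\eqref{eq:quad}, for large $m$ the map
\[
  u\longmapsto-\widehat J^{-1}\bigl(\widehat H+\mathcal N(u)\bigr)
\]
is a contraction of the ball $\|u\|_{\mathcal X}\le m^{-5}$ into itself. Its
fixed point satisfies $\|u\|_{\mathcal X}\le\epsilon_m$, and it is smooth up to
the boundary by elliptic regularity. The graph $M_g$ of the fixed point is a
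compact connected orientable minimal surface of genus $g=m-1$ with boundary
$\Gamma$.

The surface $M_g$ is parametrized by a map $\Sigma'\to S^3$ whose $C^1$
distance from the inclusion is at most $\epsilon_m$. Compose this map with the
nearest point projection of the tube in Lemma \ref{tube}. The resulting map
$\Sigma'\to\Sigma$ is again within $\epsilon_m$ of the inclusion in $C^1$. Two
points with the same image are therefore at distance at most $\epsilon_m$.
They lie in one coordinate ball or half-ball of radius $c/m$, and there the
map is injective. Hence $M_g$ is embedded.

Finally, by \eqref{eq:graph} and its analogues for the other three wings,
$\Sigma$ contains four disjoint pieces whose areas are arbitrarily close to
$2\pi$ for large $m$. With \eqref{eq:tile} this gives $|\Sigma|\to8\pi$. The
removed cap has area $2\pi(1-\cos r)$, and the other modifications change the
area by at most $\epsilon_m$. Thus $|M_g|\to6\pi+2\pi\cos r$.
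\QED

\end{document}
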